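\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{clm}[subsection]{Claim}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Borel's extension theorem in equal characteristic}
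\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K=k((t))$, where $k$ is a perfect field of characteristic $p$. A
rigid analytic map from the punctured disc over $K$ to the moduli
space of principally polarized abelian varieties of dimension $g\geq2$
can have an essential singularity, so Borel's extension theorem fails
over $K$. We prove that isogenies are the only obstruction: the family
is always isogenous to one which is meromorphic at the puncture. If a
single fibre has $p$-rank at least $g-1$, then the map itself extends
to the Satake compactification, and Borel's algebraicity theorem holds
under the same hypothesis. The bound $g-1$ is sharp.
\end{abstract}

\subjclass[2020]{Primary 14K10; Secondary 14F30, 14G22, 14L05}
\keywords{Borel extension, abelian variety, $p$-divisible group,
Newton slope}

\maketitle

\section{Introduction}

Borel's extension theorem \cite{Borel} says that a holomorphic map
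from a punctured disc to a Shimura variety of torsion-free level
extends to a map from the disc to the Baily--Borel compactification.
It implies that holomorphic maps from algebraic varieties to such a
Shimura variety are algebraic. Over non-archimedean fields, Cherry
\cite{Cherry} has proved extension theorems for maps to curves, and
Javanpeykar and Vezzani \cite{JV} have proved the Brody hyperbolicity
of the moduli space of abelian varieties in residue characteristic
zero. Oswal, Shankar and Zhu \cite{OSZ} have established both of
Borel's theorems for Shimura varieties of abelian type over discretely
valued $p$-adic fields. The extension theorem has since been carried
over to local Shimura varieties by Oswal and Pappas \cite{OP}, and to
all Shimura varieties at large primes by Bakker, Oswal, Shankar and
Yao \cite{BOSY}. The last three papers rely on $p$-adic Hodge theory.
In characteristic $p$ both theorems are false as they stand. There are
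algebraic hyperbolicity results, such as the isotriviality theorem of
Baudin, Patakfalvi and Zhang \cite{BPZ}, but we know of no extension
theorem for analytic families of abelian varieties of dimension
$g\geq2$. Here we prove one, for all $g$ and $p$ and with no
assumption on the reduction type. As in \cite{OSZ,OP,BOSY}, the ground
field has to be discretely valued.

Let $k$ be a perfect field of characteristic $p$ and $K=k((t))$. Fix
an integer $N\geq3$ prime to $p$, and assume that $k$ contains the
$N$th roots of unity. Let $\cA$ be the moduli scheme over $k$ of
principally polarized abelian varieties of dimension $g$ with level
$N$ structure, and let $\cA^*$ be its Satake compactification. We
write $\cA^{\an}$ and $\cA^{*,\an}$ for the associated rigid spaces
over $K$. Let $\Delta$ be the open unit disc over $K$ with coordinate
$z$, and $\Delta^\times=\Delta\setminus\{0\}$. Let $F$ be the fraction
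field of the ring of analytic functions on $\Delta^\times$. It
contains the field $F_0=\Frac k[[t,z]]$ of quotients of bounded
analytic functions on $\Delta$.

\begin{thm}\label{main}
Let $f:\Delta^\times\to\cA^{\an}$ be an analytic map, and let $A$ be
the corresponding abelian variety over $F$.

(a) There are an abelian variety $A_0$ over $F_0$ and an isogeny
$A\to A_0\otimes_{F_0}F$ of $p$-power degree.

(b) If the $p$-divisible group of $A\otimes_F\ov F$ is defined over
$\ov F_0$, then $f$ extends to an analytic map $\Delta\to\cA^{*,\an}$.
\end{thm}

The condition in (b) is also necessary up to shrinking the disc: if
$f$ extends, then its coordinates are quotients of bounded functions
on any smaller disc. In many cases the condition can be checked at one
point. Call a locally closed subscheme $\cC\subset\cA$ \emph{central}
if the $p$-divisible group at every geometric point of $\cC$ is
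defined over $\ov k$. Oort's central leaves \cite{Oort} are examples.
So is the open locus of $p$-rank $\geq g-1$, since the local-local
part of the $p$-divisible group has height $0$ or $2$ there. We say
that an analytic map to $\cA^{\an}$ is \emph{generically central} if,
for some central $\cC$, its image meets $\cC$ and lies in the closure
of $\cC$. Thus a map is generically central as soon as its image
contains one point of $p$-rank $\geq g-1$, for instance one ordinary
point.

\begin{thm}\label{borel}
(a) Every generically central analytic map $\Delta^\times\to\cA^{\an}$
extends to an analytic map $\Delta\to\cA^{*,\an}$.

(b) If $V$ is a smooth geometrically connected variety over $K$, then
every generically central analytic map $V^{\an}\to\cA^{\an}$ is
algebraic.

(c) Every generically central analytic map $\Gm^{\an}\to\cA^{\an}$ is
constant.
\end{thm}

The isogeny in Theorem~\ref{main} cannot be omitted. Take
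Moret-Bailly's non-constant family of supersingular abelian surfaces
over $\PP^1$ \cite{MB}, and form its product with a fixed ordinary
principally polarized abelian variety of dimension $g-2$. After
enlarging $k$, this gives a non-constant map $\PP^1\to\cA$. Its
composition with $z\mapsto\sum_{n\geq1}t^{n^2}z^{-n}$ takes some value
at infinitely many points tending to $0$, so it does not extend over
the puncture.

All fibres in this example have $p$-rank $g-2$, so the bound $g-1$ is
sharp. Moreover, by \cite[Theorem 6.4]{BPZ}, every geometric point of
$\cA$ of $p$-rank $\leq g-2$ lies on the image of a non-constant map
from $\PP^1$. Together with Theorem~\ref{borel}(c), this shows that
the non-constant analytic maps $\Gm^{\an}\to\cA^{\an}$ over finite
extensions of $K$ sweep out exactly the locus of $p$-rank $\leq g-2$.

Section 2 introduces a set of discrete valuations of $F$ which cuts
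out $k[[t,z]]$, and lifts of the relevant rings to characteristic
zero. In Section 3 we show that a Frobenius module with a lattice at
each of these valuations descends to $W(k)[[t,z]][1/p]$
(Theorem~\ref{descent}). The main point is that the largest Newton
slope produces an element lying in all the lattices at once
(Lemma~\ref{top}). In Section 4 we apply this to the Dieudonn\'e
module of $A$, and pass from the $p$-divisible group to the abelian
variety by means of the Hodge bundle (Proposition~\ref{definedover}).
Both theorems are deduced in Section 5.

\section{Facts about the Punctured Disc}

\subsection{Conventions.}
We keep the notation of the introduction, and put
$R=\cO(\Delta^\times)$ and $R_0=k[[t,z]]$. A bar denotes an algebraic
closure, with $\ov F_0\subset\ov F$. An object is \emph{defined over}
a subfield if it is isomorphic to the base change of an object over
that subfield. We write $B^{\pf}$ for the perfection of a ring $B$,
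and $\sigma$ for the Frobenius of Witt vectors. If $B$ is a subring of
a field, a $B$-\emph{lattice} in a vector space over that field is the
$B$-span of a basis. For $\gamma=(\gamma_1,\gamma_2)$ we put
$x^\gamma=t^{\gamma_1}z^{\gamma_2}$, and for a power $q$ of $p$ we put
$I_q=\{0,\ldots,q-1\}^2$.

\subsection{}\label{places}
We use two kinds of discrete valuations of $F$, and call them
\emph{places}. For a place $v$, let $F_v$ be the completion of $F$ and
$\cO_v$ its valuation ring.

A \emph{classical place} is the order of vanishing at a closed point
of $\Delta^\times$. Such a point is cut out by an irreducible
polynomial $P\in k[[t]][z]$, and $R/P^n=K[z]/P^n=\cO_v/P^n$ for all
$n$.

A \emph{monomial place} is given by a pair $w=(w_1,w_2)$ of coprime
positive integers, its \emph{weight}. Put
$v(\gamma)=w_1\gamma_1+w_2\gamma_2$ for $\gamma\in\QQ^2$, and
$|v|=w_1+w_2$. The ring $R$ consists of the series
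$\sum_{\gamma\in\ZZ^2}c_\gamma x^\gamma$ with $c_\gamma\in k$ such
that, for every weight and every $d$, only finitely many $\gamma$ have
$c_\gamma\neq0$ and $v(\gamma)<d$. The valuation of such a series is
the least $v(\gamma)$ with $c_\gamma\neq0$. Choose a basis $\pi,y$ of
the group of monomials such that $\pi$ has valuation $1$ and $y$ has
valuation $0$. Then $\cO_v=k(y)[[\pi]]$.

The pair $t,z$ is a $p$-basis of $R_0$, $R$, $F$, of every $F_v$, and
of $\cO_v$ for classical $v$. For monomial $v$, the pair $\pi,y$ is a
$p$-basis of $\cO_v$.

\begin{lem}\label{riemann}
(a) An element of $F$ which lies in every $\cO_v$ lies in $R_0$.

(b) Let $b\in\ov F$. If the image of $b$ under every $F$-embedding
$\ov F\to\ov F_v$ is integral, for every $v$, then $b\in\ov F_0$.

(c) $F\cap\ov F_0=F_0$.
\end{lem}

\begin{proof}
In (a), the classical places show that the element lies in $R$, and
the monomial places show that all its exponents are non-negative. For
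(b), apply (a) to the coefficients of the minimal polynomial of $b$
over $F$. An element of $F\cap\ov F_0$ becomes integral over $R_0$
after multiplication by a nonzero element of $R_0$. It then lies in
every $\cO_v$, so (c) follows from (a).
\end{proof}

\subsection{}\label{lifts}
Let $B$ be one of the rings above, with its $p$-basis $x_1,x_2$. It
has a $p$-adically complete, $p$-torsion free lift $\Lambda(B)$, with
a lift $\sigma$ of Frobenius which raises lifts of $x_1,x_2$ to the
$p$th power \cite[\S1]{BM}. We regard $\Lambda(B)$ as a
$\sigma$-stable subring of $W(B^{\pf})$. Modulo $p^n$ it is the
subring generated by $W_n(B^{p^{n-1}})$ and the Teichm\"uller lifts of
$x_1,x_2$. From this description we see that $t,z$ and $\pi,y$ give
the same ring $\Lambda(F_v)$, and that the inclusions among our rings
induce inclusions of their lifts. A monomial and its Teichm\"uller
lift will be denoted by the same symbol. For $q=p^n$, reduction modulo
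$p$ shows that
\begin{equation}\label{pbasis}
\Lambda(B)=\bigoplus_{\gamma\in I_q}
x_1^{\gamma_1}x_2^{\gamma_2}\,\sigma^n\Lambda(B).
\end{equation}
We have $\Lambda(R_0)=W(k)[[t,z]]$. The ring $\Lambda(R)$ consists of
the series $\sum c_\gamma x^\gamma$ over $W(k)$ which satisfy the
finiteness condition of \ref{places} modulo each power of $p$. Put
\[
S=\Lambda(R_0)[1/p],\quad E=\Lambda(F)[1/p],\quad
S_v=\Lambda(\cO_v)[1/p],\quad E_v=\Lambda(F_v)[1/p],
\]
and $\ov E=W(\ov F)[1/p]$, $\ov E_0=W(\ov F_0)[1/p]$; in these last
two symbols the bar does not denote an algebraic closure. The ring
$\Lambda(\cO_v)$ is regular local of dimension $2$, so $S_v$ is a
principal ideal domain. Note that
$S_v\cap\Lambda(F_v)=\Lambda(\cO_v)$. By successive approximation
modulo powers of $p$, an element of $\Lambda(F)$ lying in $S_v$ for
all classical $v$ lies in $\Lambda(R)$. In the same way,
Lemma~\ref{riemann}(a) shows that an element of $E$ lying in $S_v$ for
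all $v$ lies in $S$.

For a monomial place $v$, let $\ord_v$ be the $\pi$-adic valuation on
$S_v[1/\pi]$. If $s=\sum c_\gamma x^\gamma\in S[1/tz]$, then
$\ord_v(s)$ is the least $v(\gamma)$ with $c_\gamma\neq0$. Letting
$w_1/w_2$ tend to $0$ and to $\infty$, we obtain for $s\in S[1/tz]$
and any fixed $\rho<1$:
\begin{equation}\label{smallpole}
\text{if }\ord_v(s)\geq-\rho|v|\text{ for all monomial }v,
\text{ then }s\in S.
\end{equation}

\begin{lem}\label{torsion}
Let $B$ be $S$ or $S[1/tz]$. Let $X$ be a finitely generated torsion
$B$-module such that $\sigma^*X\simeq X$. Then $X=0$.
\end{lem}

\begin{proof}
Let $J\neq0$ be the annihilator of $X$. Since $\sigma$ is finite and
free, for $q=p^n$ we have
$J=\sigma^n(J)B=\bigoplus_{\gamma\in I_q}x^\gamma\sigma^n(J)$. Take an
element $\sum c_\delta x^\delta$ of $J\cap\Lambda(R_0)$ and an index
$\gamma$ with $c_\gamma\neq0$. The sum of the terms with
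$\delta\equiv\gamma\bmod q$ lies in $J$, and it tends to
$c_\gamma x^\gamma$ as $n$ grows. Ideals of the complete noetherian
local ring $\Lambda(R_0)$ are closed, so $x^\gamma\in J$. Taking $n$
so large that $\gamma\in I_q$, we get $1\in\sigma^n(J)$, and thus
$1\in J$.
\end{proof}

\subsection{}
For a monomial place $v$ and integers $e\geq1$ and $d$, put
\[
U(v,e,d)=\Lambda(R)\cap\bigl(p^e\Lambda(F_v)+\pi^d\Lambda(\cO_v)\bigr).
\]
This is the set of series such that $p^e$ divides $c_\gamma$ whenever
$v(\gamma)<d$. The finite intersections of these sets form a countable
basis of neighbourhoods of $0$ for a topology on $\Lambda(R)$.
Multiplication by any element is continuous, and the description by
series shows that $\Lambda(R)$ and $\Lambda(R)/p^e$ are complete. Call
a subset of $\Lambda(R)^r$ \emph{bounded} if for all $v$ and $e$ it is
contained in $U(v,e,d)^r$ for some $d$.

\begin{lem}\label{montel}
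(a) Let $Y_0\supset Y_1\supset\cdots$ be bounded $W(k)$-submodules of
$\Lambda(R)^r$, and let $U$ be an open $W(k)$-submodule containing
none of them. Then some element outside $U$ lies in the closure of
every $Y_n$.

(b) Let $v$ be a classical place and $L$ a submodule of
$\Lambda(\cO_v)^r$. Then $L\cap\Lambda(R)^r$ is closed in
$\Lambda(R)^r$.
\end{lem}

\begin{proof}
(a) Given a monomial place $v$, choose $v',v''$ whose weights lie on
opposite sides of that of $v$. Inequalities of the form
$v'(\gamma)\geq d'$, $v''(\gamma)\geq d''$, $v(\gamma)<d$ have only
finitely many solutions in $\ZZ^2$. Hence the image of $Y_0$ modulo
any open submodule has finite length. Choose a basis
$U=U_0\supset U_1\supset\cdots$ of open submodules. For fixed $j$, the
images of the $Y_n$ in $\Lambda(R)^r/U_j$ stabilize to a module $Z_j$.
The maps $Z_{j+1}\to Z_j$ are surjective and $Z_0\neq0$. By
completeness, an element of $\varprojlim Z_j$ with nonzero image in
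$Z_0$ is an element of $\Lambda(R)^r$ with the required properties.

(b) Lift the polynomial $P$ to $\tilde P\in\Lambda(R_0)$, and put
$J_n=(p^n,\tilde P^n)$. By Krull's theorem we may assume that $L$
contains $J_n\Lambda(\cO_v)^r$. The ring
$B=\Lambda(R)/J_n=\Lambda(\cO_v)/J_n$ is an artinian complete
intersection, hence self-injective. So every submodule of $B^r$ is an
intersection of kernels of linear forms, and it is enough to show that
$J_n\Lambda(R)$ is closed. Now $\tilde P$ is a unit in
$\Lambda(F_{v'})$ for every monomial place $v'$. Therefore
multiplication by $\tilde P^n$ is a homeomorphism of the complete
module $\Lambda(R)/p^n$ onto its image, and this image is closed.
\end{proof}

\section{Results on $\varphi$-bundles}

\begin{defn}\label{bundle}
Let $M$ be a finite dimensional $E$-vector space with a
$\sigma$-linear map $\varphi$ whose image spans $M$. Suppose that for
every place $v$ we are given an $S_v$-lattice $M_v\subset M\otimes
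E_v$ which is generated by $\varphi(M_v)$. The dual $M^\vee$ inherits
the same structure. An element of $M$ is \emph{holomorphic} if it lies
in $M_v$ for all classical $v$, and \emph{integral} if it lies in
$M_v$ for all $v$. We call $M$ a \emph{$\varphi$-bundle} if $M$ and
$M^\vee$ are spanned by holomorphic elements. We write $M^+$ for the
$S$-module of integral elements, and say that $M$ is \emph{good} if
$M^+$ spans $M$. The \emph{slopes} of $M$ are the Newton slopes of
$M\otimes\ov E$.
\end{defn}

A morphism of $\varphi$-bundles is a linear map which commutes with
$\varphi$ and maps each lattice into the corresponding lattice. Duals,
direct sums, tensor products and exterior powers of $\varphi$-bundles
are $\varphi$-bundles. The field $E$ is a $\varphi$-bundle with
$E^+=S$. The aim of this section is the following theorem.

\begin{thm}\label{descent}
Let $M$ be a $\varphi$-bundle. Then $M^+$ is a finite projective
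$S$-module, $\varphi$ induces an isomorphism $\sigma^*M^+\to M^+$, and
$M^+\otimes_SE=M$ and $M^+\otimes_SS_v=M_v$ for all $v$.
\end{thm}

\subsection{}\label{components}
Let $q=p^n$. By \eqref{pbasis}, every element $m$ of $M$, or of
$M\otimes E_v$, has a unique expansion
\[
m=\sum_{\gamma\in I_q}x^\gamma\varphi^n(m_\gamma).
\]
We call the $m_\gamma$ the \emph{$q$-components} of $m$. If $v$ is
classical and $m\in M_v$, then all $m_\gamma$ lie in $M_v$. Let $v$ be
monomial. For $m\in M_v[1/\pi]$, let $\ord_v(m)$ be the supremum of
the $d$ with $m\in\pi^dM_v$. The components of such an $m$ lie in
$M_v[1/\pi]$, and
\begin{equation}\label{ordcomp}
q\,\ord_v(m_\gamma)+v(\gamma)\geq\ord_v(m).
\end{equation}
Indeed, $\varphi^n$ takes a basis of $M_v$ to a basis, so it is enough
to check these statements for $M=E$. There they follow from
\eqref{pbasis} for $\cO_v$, which shows that $S_v$, and for monomial
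$v$ each $\pi^dS_v$, is homogeneous for the grading of $E_v$ by
monomials modulo $q$th powers.

\subsection{}\label{sub}
Let $M'$ be a $\varphi$-stable subspace of a $\varphi$-bundle $M$, and
assume that $M'$ is spanned by integral elements. Then $M'$ and $M/M'$
are $\varphi$-bundles in the following way. Since $S_v$ is a principal
ideal domain, $M'_v=M_v\cap(M'\otimes E_v)$ is a direct summand of
$M_v$, and it contains a basis of $M'$. So $M'_v$ and $M_v/M'_v$ are
lattices. They are $\varphi$-stable, and the determinants of $\varphi$
on them are units, because their product is a unit. Clearly $M'$,
$M/M'$ and $M'^\vee$ are spanned by holomorphic elements. To see this
for $(M/M')^\vee$, choose holomorphic bases $m_j$ of $M'$ and $\ell_i$
of $M^\vee$. The matrix $(\ell_i(m_j))$ has entries in the domain
$\Lambda(R)[1/p]$. Hence the annihilator of $M'$ is spanned by
combinations of the $\ell_i$ with coefficients in that domain.

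The next lemma is our source of integral elements. Taking components
is a form of Dwork's operator $\psi$, and the passage to the limit is
modelled on the construction of $D^\sharp$ for \'etale
$\varphi$-modules \cite{Colmez}. For the use of an extreme slope to
bound the iterates of Frobenius, compare \cite{Katz} and
\cite[Section 5]{dJ}.

\begin{lem}\label{top}
Let $M$ be a $\varphi$-bundle and $M'\subset M$ a $\varphi$-stable
subspace such that the largest slope of $M$ occurs in $M/M'$. Then
$M^+$ is not contained in $M'$. In particular $M^+\neq0$ if $M\neq0$.
\end{lem}

\begin{proof}
Identify $M$ with $E^r$ by a holomorphic basis of $M^\vee$. Put
$L_v=M_v\cap\Lambda(F_v)^r$. This is a finitely generated reflexive
module over the two-dimensional regular local ring $\Lambda(\cO_v)$,
so it is free, and a basis of it is also a basis of $\Lambda(F_v)^r$.
For classical $v$ we have $L_v\subset\Lambda(\cO_v)^r$. Thus the
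holomorphic elements of $\Lambda(F)^r$ lie in $\Lambda(R)^r$.

Let $a/h$ be the largest slope, with $h\geq1$, and let $\Phi_n$ be the
matrix of $\varphi^{hn}$. The Dieudonn\'e--Manin classification gives
an integer $c\geq0$ such that $p^{c+an}\Phi_n^{-1}$ has entries in
$\Lambda(F)$ for all $n\geq0$. It also gives a nonzero linear form
$\theta:M\otimes\ov E\to\ov E$ which vanishes on $M'$ and satisfies
$\theta\circ\varphi^h=p^a\sigma^h\circ\theta$. We scale $\theta$ so
that its coefficients lie in $W(\ov F)$. Choose a holomorphic
$m\in\Lambda(F)^r$ with $\theta(m)\neq0$, and write $\theta(m)=p^bu$
with $u\in W(\ov F)^\times$.

For $q=p^{hn}$ and $\gamma\in I_q$, let $T_{n,\gamma}$ be the additive
map sending an element to $p^{c+an}tz$ times its $q$-component of
index $\gamma$. By the choice of $c$, it preserves $\Lambda(F)^r$ and
each $\Lambda(F_v)^r$. Let $Y_n$ be the $W(k)$-module generated by all
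$T_{j,\gamma}(m)$ with $j\geq n$. These elements are holomorphic by
\ref{components}, so $Y_n\subset\Lambda(R)^r$.

Let $v$ be a monomial place and $e\geq1$. For some $d\geq0$ we can
write $m=m'+p^em''$ with $m'\in\pi^{-d}L_v$ and
$m''\in\Lambda(F_v)^r$. As $v(\gamma)<q|v|$, inequality
\eqref{ordcomp} gives $\ord_v(T_{n,\gamma}(m'))>-d/q$. Therefore
\begin{equation}\label{improve}
Y_0\subset\pi^{-d}L_v+p^e\Lambda(F_v)^r,\qquad
Y_n\subset L_v+p^e\Lambda(F_v)^r\quad\text{if }p^{hn}\geq d.
\end{equation}
In particular $Y_0$ is bounded.

Next we show that the $Y_n$ do not shrink to zero. Fix a monomial
place $v_0$ and an $F$-embedding of $\ov F$ into $C=\ov F_{v_0}$. Put
\[
J=p^{b+c+1}W(C)+(tz)^2W(\cO_C),\qquad
U=\Lambda(R)^r\cap\theta^{-1}(J).
\]
Then $J$ is a $W(\cO_C)$-module and $U$ is an open $W(k)$-submodule.
Applying $\sigma^{-hn}\circ\theta$ to the expansion of $m$ in
$q$-components, we get
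\[
\sum_{\gamma\in I_q}x^{\gamma/q}\,\theta(T_{n,\gamma}(m))
=p^{b+c}\,tz\,\sigma^{-hn}(u).
\]
If $Y_n\subset U$, then the right side lies in $J$, and the residue
class $u_0\in C^\times$ of $u$ satisfies $u_0^{1/q}\in tz\,\cO_C$.
This fails for large $n$. As the $Y_n$ decrease, none of them lies in
$U$.

By Lemma~\ref{montel}(a), there is an element $m_\infty\notin U$ in
the closure of every $Y_n$. Since $\theta(m_\infty)\neq0$, it does not
lie in $M'$. It lies in $L_v$ for classical $v$ by
Lemma~\ref{montel}(b). For monomial $v$, the group
$L_v+p^e\Lambda(F_v)^r$ meets $\Lambda(R)^r$ in an open, hence closed,
subgroup. By \eqref{improve} it contains $m_\infty$ for every $e$, so
$m_\infty\in L_v$. Thus $m_\infty\in M^+$.
\end{proof}

\begin{lem}\label{good}
Let $M$ be a good $\varphi$-bundle. Then $M^\vee$ is good, and
Theorem~\ref{descent} holds for $M$. If $M\to M''$ is a surjective
morphism of $\varphi$-bundles, then $M''$ is good and $M^+\to M''^+$
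is surjective.
\end{lem}

\begin{proof}
Let $r=\dim M>0$. By Lemma~\ref{top}, $\det M^\vee$ is good, and hence
so is $M^\vee=\wedge^{r-1}M\otimes\det M^\vee$. An integral basis of
$M^\vee$ embeds $M^+$ into $S^r$. So $M^+$ is finitely generated and
$M^+\otimes_SE=M$.

The map $\sigma^*M^+\to M^+$ is injective by the uniqueness of
components. To prove that it is surjective, we must show that every
$p$-component $m'$ of an integral element is integral. By
\ref{components}, $m'$ is holomorphic and
\begin{equation}\label{mprime}
\ord_v(m')\geq-(1-1/p)|v|\quad\text{for all monomial }v.
\end{equation}
So $tzm'\in M^+$, and $\sigma^*M^+\to M^+$ becomes bijective after
inverting $tz$. The same holds for the good $\varphi$-bundles $M^\vee$
and $M\otimes M^\vee$. By Lemma~\ref{torsion}, the cokernel of
\begin{equation}\label{tensor}
M^+\otimes_S(M^\vee)^+\longrightarrow(M\otimes M^\vee)^+
\end{equation}
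vanishes after inverting $tz$. Hence for some $d\geq0$ we can write
$(tz)^d\,\id=\sum_im_i\otimes\ell_i$ with $m_i$ and $\ell_i$ integral.

Let $q>d$ be a large power of $p$, and put $\epsilon=d/q$ and
$\nu=(d,d)$. We assume $10r\epsilon<1/p$. The identity is fixed by
$\varphi$, so taking $q$-components of index $\nu$ gives
\[
\id=\sum_i\ \sum_{\gamma+\delta\equiv\nu\bmod q}
m_{i,\gamma}\otimes x^{(\gamma+\delta-\nu)/q}\ell_{i,\delta}.
\]
Rewrite this as $\id=\sum_ju_j\otimes\lambda_j$, and let $\alpha_j$ be
the value of $\gamma/q$ for the $j$th term. The $u_j$ and $\lambda_j$
are holomorphic, and by \eqref{ordcomp}, for all monomial $v$,
\[
\ord_v(u_j)\geq-v(\alpha_j),\qquad
\ord_v(\lambda_j)\geq v(\alpha_j)-\epsilon|v|.
\]
In particular all $\lambda_i(u_j)$ lie in $S[1/tz]$. By the
Cauchy--Binet formula, the determinants
$\det(\lambda_i(u_j))_{i,j\in H}$ add up to $1$, where $H$ runs over
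the sets of $r$ indices. Each of them has $\ord_v\geq-r\epsilon|v|$,
so it lies in $S$ by \eqref{smallpole}. Hence one of them, say $D$
with $H=\{1,\ldots,r\}$, has nonzero constant term. Then for all
monomial $v$,
\[
0=\ord_v(D)\geq\sum_{j=1}^r
\bigl(\ord_v(u_j)+\ord_v(\lambda_j)\bigr).
\]
It follows that $0\leq\ord_v(u_j)+v(\alpha_j)\leq r\epsilon|v|$ for
$j\leq r$. But $\ord_v(u_j)$ is an integer. Using the weights $(1,1)$
and $(1,2)$, we find $\beta_j\in\ZZ^2$ such that both coordinates of
$\alpha_j-\beta_j$ have absolute value at most $4r\epsilon$. Replace
$u_j$ by $x^{\beta_j}u_j$ and $\lambda_j$ by $x^{-\beta_j}\lambda_j$.
This does not change $D$, and now
\[
\ord_v(u_j)\geq-5r\epsilon|v|,\qquad
\ord_v(\lambda_j)\geq-5r\epsilon|v|\qquad(j\leq r).
\]
By \eqref{smallpole} and \eqref{mprime}, the elements $\lambda_i(u_j)$
and $\lambda_i(m')$ lie in $S$ for $i,j\leq r$. Cramer's rule gives
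$Dm'\in\sum_{j\leq r}Su_j$, so $\ord_v(m')\geq-5r\epsilon|v|$. Since
$\epsilon$ can be taken arbitrarily small, $m'$ is integral.

We have shown that $\sigma^*M^+\simeq M^+$ for every good $M$. So
Lemma~\ref{torsion} applies over $S$, and \eqref{tensor} is
surjective. Thus $\id=\sum m_i\otimes\ell_i$ with $m_i$ and $\ell_i$
integral. This shows that $M^+$ is projective and generates each
$M_v$, whence $M^+\otimes_SS_v=M_v$. Finally, $M''$ is spanned by the
image of $M^+$, and Lemma~\ref{torsion} applies to the cokernel of
$M^+\to M''^+$.
\end{proof}

\begin{lem}\label{extension}
Let $Q$ be a $\varphi$-bundle, and let $e\in Q^+$ be a nonzero element
which is fixed by $\varphi$ and generates a direct summand of each
$Q_v$. If $Q/Ee$ is good, then $Q$ is good.
\end{lem}

\begin{proof}
Let $Q'$ be the span of $Q^+$, and suppose that $Q''=Q/Q'$ is nonzero.
By \ref{sub} and Lemma~\ref{good}, $Q'$ and $Q''$ are good
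$\varphi$-bundles, and $(Q/Ee)^+\to Q''^+$ has an $S$-linear section.
This gives a linear section $s:Q''\to Q/Ee$ which respects the
lattices. Let $Q_1\subset Q$ be the preimage of $s(Q'')$. Applying
Lemma~\ref{good} to the morphism $Q'^\vee\to E$ given by evaluation at
$e$, we find an integral $\ell\in Q'^\vee$ with $\ell(e)=1$. Then
\[
Q=Q_1\oplus\ker\ell,
\]
and each $Q_v$ decomposes accordingly.

The subspace $Q_1$ need not be $\varphi$-stable. Let $\varphi_1$ be
the composition of $\varphi|_{Q_1}$ with the projection to $Q_1$. It
preserves the lattices, fixes $e$, and induces $\varphi$ on
$Q_1/Ee=Q''$. So $(Q_1,\varphi_1)$ is a $\varphi$-bundle, each lattice
$Q_{1,v}$ is an extension of $Q''_v$ by $S_ve$, and
\[
Q_1^+=Q^+\cap Q_1\subset Ee.
\]
If $Q''$ has a slope $\geq0$, then the largest slope of $Q_1$ occurs
in $Q_1/Ee$, and this contradicts Lemma~\ref{top}.

Assume that all slopes of $Q''$ are negative. Then $\varphi$ is
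$p$-adically topologically nilpotent on $Q''^\vee$ and on
$Q''^\vee\otimes E_v$. For $\ell_0\in Q_1^\vee$ with $\ell_0(e)=1$,
the sequence $\varphi_1^n(\ell_0)$ therefore converges to an element
$\ell_\infty\in Q_1^\vee$ with $\ell_\infty(e)=1$. Every $\ell_0\in
Q_1^\vee\otimes E_v$ with $\ell_0(e)=1$ gives the same limit. We can
take $\ell_0$ in the lattice at $v$, which is $p$-adically closed.
Hence $\ell_\infty$ is integral. So $\ker\ell_\infty\to Q''$ is an
isomorphism which identifies the lattices, and every element of
$Q''^+\neq0$ lifts to $Q_1^+$. This again contradicts
$Q_1^+\subset Ee$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{descent}]
By Lemma~\ref{good}, we only have to show that $M$ is good. We argue
by induction on $\dim M$, and assume $M\neq0$. Let $M'$ be the span of
$M^+$. It is good, and it is nonzero by Lemma~\ref{top}. So $M''=M/M'$
is good by induction.

Let $Z\subset M'^\vee\otimes M'$ be the kernel of the trace, and put
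$e=(\dim M')^{-1}\id_{M'}$. Since $S$ is a $\QQ$-algebra, the
decomposition $M'^\vee\otimes M'=Z\oplus Ee$ respects $\varphi$ and
the lattices. So $Z$ is spanned by integral elements, and
$Q=(M'^\vee\otimes M)/Z$ is a $\varphi$-bundle by \ref{sub}. The
quotient $Q/Ee=M'^\vee\otimes M''$ is good, so $Q$ is good by
Lemma~\ref{extension}. By Lemma~\ref{good} there is an integral
$\ell\in Q^\vee$ with $\ell(e)=1$. Viewed as an element of
$M'\otimes M^\vee$, it is a linear map $M\to M'$ which respects the
lattices and is the identity on $M'$. Its kernel maps isomorphically
to $M''$, identifying the lattices. Hence every element of $M''^+$
lifts to $M^+\subset M'$. It follows that $M''^+=0$, so $M''=0$.
\end{proof}

\section{$\varphi$-bundles Associated to Abelian Varieties}

We write $\DD$ for the contravariant Dieudonn\'e crystal \cite{BBM},
evaluated on $\Lambda(B)$ over the rings $B$ of Section 2, and on the
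Witt vectors over a perfect ring. It is exact and commutes with base
change. The module $\omega_G$ of invariant differentials of a
$p$-divisible group $G$ is naturally a submodule of $\DD(G)/p$.

\subsection{}\label{models}
Let $v$ be a place, and let $C=\ov F_v$, with valuation ring $\cO_C$.
If $v$ is classical, let $\pi$ be any uniformizer of $F_v$. Fix a
subgroup $\pi^{\QQ}\subset C^\times$ which contains $\pi$ and maps
isomorphically to the value group. We recall a construction of Raynaud
\cite[\S4]{Raynaud}, which is also used in \cite[\S4]{KT}.

Let $B$ be an abelian variety over $C$. It has a semi-abelian model
over the valuation ring of a finite extension of $F_v$. Uniformization
(see also \cite[Chapters II and III]{FC}) attaches to $B$,
functorially, an extension $\tilde B$ of an abelian scheme by a torus
$T$ over $\cO_C$, a finite free $\ZZ$-module $Y$, and a homomorphism
$u:Y\to\tilde B(C)$. The group $\tilde B$ has the same invariant
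differentials as the semi-abelian model. The group $B[p^\infty]$ is
the $p$-divisible group of the $1$-motive $u$, which is an extension
of $Y\otimes\QQ_p/\ZZ_p$ by $\tilde B[p^\infty]_C$. According to the
decomposition
\[
\tilde B(C)=\tilde B(\cO_C)\times\bigl(X_*(T)\otimes\pi^{\QQ}\bigr),
\]
write $u=u_1+u_2$. Let $G_v(B)$ be the $p$-divisible group over
$\cO_C$ of the $1$-motive $u_1$, and let $H$ be the $p$-divisible
group over $C$ of the $1$-motive $u_2:Y\to T_C$. Then $B[p^\infty]$ is
the Baer sum of $G_v(B)_C$ and the pushout of $H$ along
$T[p^\infty]\to\tilde B[p^\infty]$. As $C$ is perfect, the extension
$H$ has a unique splitting. We obtain a functorial isomorphism
$B[p^\infty]\simeq G_v(B)_C$ which is the identity on
$\tilde B[p^\infty]_C$.

Thus $\DD_v(B)=\DD(G_v(B))$ is a $W(\cO_C)$-submodule of $\DD(B)$ with
$\DD_v(B)\otimes W(C)=\DD(B)$, and it has the following properties.

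(i) An isogeny $B\to B'$ identifies $\DD_v(B')[1/p]$ with
$\DD_v(B)[1/p]$.

(ii) The invariant differentials of the semi-abelian model of $B$ lie
in $\DD_v(B)/p$.

\subsection{}
Let $f:\Delta^\times\to\cA^{\an}$ be an analytic map, and embed
$\cA^*$ into a projective space. Since $K$ is discretely valued, line
bundles on $\Delta^\times$ are trivial, and finitely many functions
without a common zero generate the unit ideal of $R$ \cite{Lazard}. So
$f$ is given by a morphism $\Spec R\to\cA$. In particular $A$ is the
generic fibre of an abelian scheme $A_R$ over $R$.

\begin{lem}\label{dieudonne}
The $E$-vector space $M=\DD(A)[1/p]$ has the structure of a
$\varphi$-bundle such that for every place $v$, with $C=\ov F_v$,
\[
M_v\otimes_{S_v}W(\cO_C)[1/p]=\DD_v(A_C)[1/p].
\]
\end{lem}

\begin{proof}
For classical $v$, put $M_v=\DD(A_R)\otimes S_v$. As $\DD(A_R)$ is a
finite projective $\Lambda(R)$-module, $M$ and $M^\vee$ are spanned by
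holomorphic elements.

Let $v$ be monomial. Because of the level structure, $A$ has
semistable reduction over $\cO_v$ \cite[Expos\'e IX, 4.7]{SGA7}. So
its uniformization is defined over $F_v$, with $T$ and $Y$ split by an
unramified extension. The map $u_2$ takes values in
$X_*(T)\otimes\pi^{\ZZ}$, and $u_1$, $u_2$ are Galois equivariant.
Hence $G_v(A_C)$ comes from a $p$-divisible group $G$ over $\cO_v$,
the group $H$ comes from $F_v$, and the description of $A[p^\infty]$
as a Baer sum holds over $F_v$.

We claim that the splitting of $\DD(H)$ over $W(C)$ is defined over
$\Lambda(F_v)$. The groups $Y$ and $T$ lift uniquely to
$\Lambda(F_v)$, and we lift $u_2$ by using the Teichm\"uller lift of
$\pi$. Since $\sigma(\pi)=\pi^p$, the relative Frobenius of the
$1$-motive $u_2$ lifts as well. So the Hodge filtration of the lift is
a $\varphi$-stable complement to $\DD(Y\otimes\QQ_p/\ZZ_p)$ in
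$\DD(H)$. Over $W(C)$ there is only one such complement, because the
submodule has slope $0$ and the quotient has slope $1$. This proves
the claim.

As $\DD$ respects Baer sums, the isomorphism
$\DD(A_C)\simeq\DD(G_C)$ of \ref{models} descends to a
$\varphi$-equivariant isomorphism
$\DD(A)\otimes\Lambda(F_v)\simeq\DD(G)\otimes\Lambda(F_v)$. We put
$M_v=\DD(G)[1/p]$.
\end{proof}

\begin{prop}\label{definedover}
Let $B$ be an abelian variety over $\ov F$ which is isogenous to
$A_{\ov F}$. If $B[p^\infty]$ is defined over $\ov F_0$, then so is
$B$.
\end{prop}

\begin{proof}
By Zarhin's trick \cite{Zarhin}, $(B\times B^\vee)^4$ has a principal
polarization. By Chow's theorem \cite[\S3]{ConradChow}, homomorphisms
and abelian subvarieties of abelian varieties are unchanged by an
extension of algebraically closed fields. So we may replace $A$ by
$A^8$ and $B$ by $(B\times B^\vee)^4$, and assume that $B$ comes from
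a point $\xi\in\cA(\ov F)$.

Let $M$ be as in Lemma~\ref{dieudonne}. By Theorem~\ref{descent}, an
isogeny identifies $\DD(B)[1/p]$ with $M^+\otimes_S\ov E$. By
assumption $\DD(B)=D_0\otimes W(\ov F)$ for a Dieudonn\'e module $D_0$
over $\ov F_0$. By the Dieudonn\'e--Manin classification, morphisms of
isocrystals are also unchanged by an extension of algebraically closed
fields. Hence
\[
D_0[1/p]=M^+\otimes_S\ov E_0 .
\]

Let $\ell\in D_0^\vee$, and write $\ell=\sum a_i\ell_i$ with
$\ell_i\in(M^\vee)^+$ and $a_i\in\ov E_0$. After changing $\ell$ by an
element of $pD_0^\vee$, each $a_i$ is a finite sum of terms $p^j[b]$
with $b\in\ov F_0$. After multiplying $\ell$ by the Teichm\"uller lift
of a nonzero element of $R_0$, all these $b$ are integral over $R_0$.
Now take any place $v$ and any $F$-embedding $\ov F\to C=\ov F_v$. By
Lemma~\ref{dieudonne} and \ref{models}(i),
\[
\ell(\DD_v(B_C))\subset W(\cO_C)[1/p]\cap W(C)=W(\cO_C).
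\]
Therefore the dual of $\DD(B)/p$ is spanned by linear forms which map
$\DD_v(B_C)/p$ into $\cO_C$ for all places and all embeddings at once.
Choose $\dim B$ of them which are linearly independent on $\omega_B$.
Their exterior product is an isomorphism
\[
\delta:\det\omega_B\longrightarrow\ov F.
\]
By \ref{models}(ii), $\delta$ maps the determinant of the invariant
differentials of the semi-abelian model of $B_C$ into $\cO_C$, again
for all places and embeddings.

We use the following facts from \cite[IV.6.7 and V.2.5]{FC}. The
universal abelian scheme extends to a semi-abelian scheme over a
proper toroidal compactification of $\cA$. For some $n>0$, the
sections $s_0,\ldots,s_m$ of the $n$th power of the determinant of its
Hodge bundle define a projective embedding of $\cA^*$. By properness,
$\xi$ extends to an $\cO_C$-point of the toroidal compactification,
and the pullback of the semi-abelian scheme is the semi-abelian model
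of $B_C$. So the elements $\delta^{\otimes n}(s_i(\xi))\in\ov F$ are
integral under every embedding $\ov F\to\ov F_v$ over $F$. By
Lemma~\ref{riemann}(b) they lie in $\ov F_0$. They are homogeneous
coordinates of $\xi$, so $\xi\in\cA(\ov F_0)$.
\end{proof}

\section{The proof}

Step 1: Theorem~\ref{main}(b). By Proposition~\ref{definedover},
$A_{\ov F}$ is defined over $\ov F_0$. Then so are its polarization
and its level structure. By Lemma~\ref{riemann}(c), the point of
$\cA(F)$ given by $f$ lies in $\cA(F_0)$. The ring $R_0[1/t]$ is a
principal ideal domain. So in a projective embedding of $\cA^*$ this
point has homogeneous coordinates in $R_0[1/t]$ which generate the
unit ideal. They are analytic functions on $\Delta$ without a common
zero, and they define the extension $\Delta\to\cA^{*,\an}$.

\medskip

Step 2: Theorem~\ref{main}(a). Let $M=\DD(A)[1/p]$, and put
\[
D_0=\DD(A_{F^{\pf}})\cap
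\bigl(M^+\otimes_SW(F_0^{\pf})[1/p]\bigr).
\]
By Theorem~\ref{descent}, this is a $W(F_0^{\pf})$-lattice stable
under $\varphi$ and $p\varphi^{-1}$, and $D_0\otimes W(F^{\pf})$ has
finite colength in $\DD(A_{F^{\pf}})$. By Dieudonn\'e theory over
perfect fields, it corresponds to an isogeny $A_{F^{\pf}}\to B$ of
$p$-power degree such that $B[p^\infty]$ is defined over $F_0^{\pf}$.
The isogeny is defined over $F^{1/p^n}$ for some $n$. Twisting by
Frobenius, we get isogenies
\[
A\longrightarrow A^{(p^n)}\longrightarrow B^{(p^n)}
\]
over $F$. The $p$-divisible group of $B^{(p^n)}\otimes\ov F$ is still
defined over $\ov F_0$. By Proposition~\ref{definedover}, so is
$B^{(p^n)}\otimes\ov F$ itself. Choose a polarization of $B^{(p^n)}$
over $F$. With the basis of the $N$-torsion inherited from $A$, it
gives an $F$-point of a quasi-projective fine moduli scheme
\cite[Chapter 7]{GIT}. As in Step 1, this point is rational over
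$F\cap\ov F_0=F_0$. Thus $B^{(p^n)}=A_0\otimes_{F_0}F$ for an abelian
variety $A_0$ over $F_0$.

\medskip

Step 3: Theorem~\ref{borel}(a). Let $\cC$ be central, and suppose that
the image of $f$ meets $\cC$ and lies in its closure. As $\cC$ is open
in its closure, the generic point of $\Spec R$ maps to $\cC$. So the
$p$-divisible group of $A_{\ov F}$ is defined over $\ov k$, and Step 1
applies.

\medskip

Step 4: Theorem~\ref{borel}(b). A finite extension of $K$ is again a
Laurent series field over a perfect field, so Step 3 applies over it.
Let $f:V^{\an}\to\cA^{\an}$ be generically central with respect to
$\cC$.

First let $V$ be a curve. After a finite extension of $K$, it has a
smooth compactification whose points at infinity are rational. The
complement of $f^{-1}(\cC)$ is discrete, so $f$ is generically central
on a punctured disc around each point at infinity. By Step 3 it
extends to the compactification. By rigid GAGA, $f$ is algebraic over
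this finite extension.

To pass from curves to higher dimension (compare \cite{JK}), we use
the following version of a classical theorem on separately algebraic
functions \cite[Chapter IX]{BoMa}.

\begin{clm}\label{separate}
Let $c\in K\langle z_1,\ldots,z_n\rangle$. Suppose that whenever $n-1$
of the variables are given values in $\cO_K$, the result is an
algebraic function of the remaining variable. Then $c$ is algebraic
over $K(z_1,\ldots,z_n)$.
\end{clm}

\begin{proof}
We use induction on $n$. Write $u=z_1$ and $z'=(z_2,\ldots,z_n)$. Let
$\Omega$ be the algebraic closure of $K(z')$ in $\Frac K\langle
z'\rangle$. By induction, $c(a,z')\in\Omega$ for all $a\in\cO_K$.

For $d\geq1$, let $X_d$ be the set of $b\in\cO_K^{n-1}$ such that the
functions $u^ic(u,b)^j$ with $0\leq i,j\leq d$ are linearly dependent
over $K$. This is the common zero set of the determinants
$\det\bigl(a_s^{\,i}c(a_s,z')^j\bigr)_{s,(i,j)}$, where $(a_s)$ runs
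over the $(d+1)^2$-tuples in $\cO_K$. The closed sets $X_d$ cover
$\cO_K^{n-1}$, so by Baire's theorem one of them has an interior
point. For this $d$, all the determinants vanish identically. Hence
the vectors $(a^ic(a,z')^j)_{i,j}$ with $a\in\cO_K$ span a proper
subspace of $\Omega^{(d+1)^2}$. So there are $b_{ij}\in\Omega$, not
all zero, such that $\sum b_{ij}u^ic^j$ vanishes for every
$u\in\cO_K$, and therefore identically. Thus $c$ is algebraic over
$\Omega(u)$.
\end{proof}

Now let $\dim V=n$, and let $K'$ be the residue field of a point of
$f^{-1}(\cC)$. Choose \'etale coordinates on $V_{K'}$ centred at this
point. After scaling, they identify a neighbourhood $U$ of the point
with the closed unit polydisc, and $f$ maps $U$ into an affine open
subset of $\cC$. Let $c\in\cO(U)$ be the pullback of a regular
function on that subset. A disc in $U$ which is parallel to an axis
and passes through a $K'$-point lies on a smooth geometrically
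connected curve in $V_{K'}$. The restriction of $f$ to this curve is
generically central. By the case of curves and Claim~\ref{separate},
$c$ is algebraic over the function field of $V$.

Let $Z\subset V\times_K\cA_K$ be the reduced closure of the image of
$\Spec\Frac\cO(U)$. We have just shown that $\dim Z=n$. The pullback
of the ideal of $Z$ under $(\id,f)$ vanishes near one point of the
smooth connected space $V^{\an}$, so it vanishes everywhere. Hence the
graph of $f$ is a closed analytic subspace of $Z^{\an}$ of dimension
$n$. Since $Z^{\an}$ is reduced and irreducible
\cite[Theorem 2.3.1]{ConradIrr}, the graph is all of $Z^{\an}$. So
$Z\to V$ is an isomorphism after analytification, hence an
isomorphism, and $f$ is algebraic.

\medskip

Step 5: Theorem~\ref{borel}(c). By Step 4, $f$ gives an abelian scheme
over $\Gm$ over $\ov K$. Let $A$ be its generic fibre and $l\neq p$ a
prime. The reduction at $0$ and $\infty$ is semistable. So the
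monodromy on the $l$-adic Tate module is tame, and it is topologically
generated by one unipotent element. It is also semisimple
\cite[3.4.13]{Deligne}, so it is trivial. Thus all $l$-power torsion
points of $A$ are rational over $\ov K(z)$. By the Lang--N\'eron
theorem \cite{ConradChow}, the $\ov K(z)/\ov K$-trace $A_1$ of $A$ is
then isogenous to $A$.

Over an algebraic closure of $\ov K(z)$, the $p$-divisible groups of
$A_1$ and $A$ are both defined over $\ov K$. So the homomorphism
between them is defined over $\ov K$, and hence so is the kernel of
the isogeny $A_1\to A$. It follows that the geometric generic fibre is
defined over $\ov K$, together with its polarization and level
structure. This means that $f$ is constant. \qed

\begin{rem}
Let $X$ be an open subset of a projective variety $X^*$ over $k$, with
a quasi-finite morphism $X\to\cA$. Let $f:\Delta^\times\to X^{\an}$ be
an analytic map whose composition with $X\to\cA$ is generically
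central. By Steps 1 and 3, the corresponding point of $X(F)$ is
algebraic over $F_0$, so it lies in $X(F_0)$. As in Step 1, $f$
extends to $\Delta\to X^{*,\an}$. This applies to the special fibre of
a Shimura variety of Hodge type, of sufficiently small level and
hyperspecial at $p$, whenever $f$ meets the $\mu$-ordinary locus. The
reason is that the $p$-divisible group is geometrically constant on
that locus \cite{Wortmann}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BOSY} B. Bakker, A. Oswal, A.N. Shankar and Z. Yao,
\textit{$p$-adic hyperbolicity for Shimura varieties and period
images}, arXiv:2509.25461

\bibitem{BPZ} J. Baudin, Zs. Patakfalvi and Y. Zhang,
\textit{Hyperbolicity of moduli spaces of $K$-trivial varieties in
positive characteristic}, arXiv:2612.50888

\bibitem{BBM} P. Berthelot, L. Breen and W. Messing,
\textit{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in
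Math. \textbf{930}, Springer (1982)

\bibitem{BM} P. Berthelot and W. Messing, \textit{Th\'eorie de
Dieudonn\'e cristalline III}, in: The Grothendieck Festschrift I,
Progr. Math. \textbf{86}, Birkh\"auser (1990)

\bibitem{BoMa} S. Bochner and W.T. Martin, \textit{Several Complex
Variables}, Princeton University Press (1948)

\bibitem{Borel} A. Borel, \textit{Some metric properties of arithmetic
quotients of symmetric spaces and an extension theorem}, J.
Differential Geom. \textbf{6} (1972), pp. 543--560

\bibitem{Cherry} W. Cherry, \textit{Non-Archimedean big Picard
theorems}, arXiv:math/0207081

\bibitem{Colmez} P. Colmez, \textit{$(\varphi,\Gamma)$-modules et
repr\'esentations du mirabolique de $\mathrm{GL}_2(\QQ_p)$},
Ast\'erisque \textbf{330} (2010), pp. 61--153

\bibitem{ConradIrr} B. Conrad, \textit{Irreducible components of rigid
spaces}, Ann. Inst. Fourier \textbf{49} (1999), pp. 473--541

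\bibitem{ConradChow} B. Conrad, \textit{Chow's $K/k$-image and
$K/k$-trace, and the Lang--N\'eron theorem}, Enseign. Math.
\textbf{52} (2006), pp. 37--108

\bibitem{Deligne} P. Deligne, \textit{La conjecture de Weil II}, Publ.
Math. IH\'ES \textbf{52} (1980), pp. 137--252

\bibitem{FC} G. Faltings and C.-L. Chai, \textit{Degeneration of
Abelian Varieties}, Ergeb. Math. Grenzgeb. (3) \textbf{22}, Springer
(1990)

\bibitem{SGA7} A. Grothendieck, \textit{Groupes de monodromie en
g\'eom\'etrie alg\'ebrique} (SGA 7 I), Lecture Notes in Math.
\textbf{288}, Springer (1972)

\bibitem{JK} A. Javanpeykar and R. Kucharczyk, \textit{Algebraicity of
analytic maps to a hyperbolic variety}, Math. Nachr. \textbf{293}
(2020), pp. 1490--1504

\bibitem{JV} A. Javanpeykar and A. Vezzani, \textit{Non-archimedean
hyperbolicity and applications}, J. Reine Angew. Math. \textbf{778}
(2021), pp. 1--29

\bibitem{dJ} A.J. de Jong, \textit{Homomorphisms of Barsotti--Tate
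groups and crystals in positive characteristic}, Invent. Math.
\textbf{134} (1998), pp. 301--333

\bibitem{KT} K. Kato and F. Trihan, \textit{On the conjectures of
Birch and Swinnerton-Dyer in characteristic $p>0$}, Invent. Math.
\textbf{153} (2003), pp. 537--592

\bibitem{Katz} N. Katz, \textit{Slope filtration of $F$-crystals},
Ast\'erisque \textbf{63} (1979), pp. 113--164

\bibitem{Lazard} M. Lazard, \textit{Les z\'eros d'une fonction
analytique d'une variable sur un corps valu\'e complet}, Publ. Math.
IH\'ES \textbf{14} (1962), pp. 47--75

\bibitem{MB} L. Moret-Bailly, \textit{Familles de courbes et de
vari\'et\'es ab\'eliennes sur $\PP^1$, I and II}, Ast\'erisque
\textbf{86} (1981), pp. 109--140

\bibitem{GIT} D. Mumford, J. Fogarty and F. Kirwan, \textit{Geometric
Invariant Theory}, third edition, Springer (1994)

\bibitem{Oort} F. Oort, \textit{Foliations in moduli spaces of abelian
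varieties}, J. Amer. Math. Soc. \textbf{17} (2004), pp. 267--296

\bibitem{OP} A. Oswal and G. Pappas, \textit{$p$-adic Borel extension
for local Shimura varieties}, arXiv:2502.14109

\bibitem{OSZ} A. Oswal, A.N. Shankar and X. Zhu, with an appendix by
A. Patel, \textit{$p$-adic hyperbolicity for moduli spaces of abelian
motives}, arXiv:2310.06104

\bibitem{Raynaud} M. Raynaud, \textit{$1$-motifs et monodromie
g\'eom\'etrique}, Ast\'erisque \textbf{223} (1994), pp. 295--319

\bibitem{Wortmann} D. Wortmann, \textit{The $\mu$-ordinary locus for
Shimura varieties of Hodge type}, arXiv:1310.6444

\bibitem{Zarhin} Yu.G. Zarhin, \textit{A finiteness theorem for
unpolarized Abelian varieties over number fields with prescribed
places of bad reduction}, Invent. Math. \textbf{79} (1985),
pp. 309--321

\end{thebibliography}
\end{document}
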